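\documentclass[a4paper,12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ass}[thm]{Assumption}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Ex}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\sw}{\mathsf w}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\kb}{\kappa^{\mathrm b}}
\newcommand{\kf}{\kappa^{\mathrm f}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\supp}{\operatorname{supp}}

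\begin{document}

\title{Strain-gradient plasticity as the continuum limit of \\
interacting dislocations at positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive a continuum theory of plasticity from the Gibbs measure of planar edge dislocations on multiple slip systems. The number of dislocations, their positions and their Burgers vectors are random, and no separation is imposed. The temperature $T$ stays fixed while the core size $\delta$ and the activity tend to zero, the latter arbitrarily slowly. For every $T$ below the Kosterlitz--Thouless temperature we prove a large deviation principle at speed $|\log\delta|^2$ for the net Burgers density. The rate function is the energy of strain-gradient plasticity, with the self-energy $|\xi|^2$ of a dislocation replaced by the free energy $|\xi|^2-2T$. In particular, the crystal has a yield stress which softens with temperature. For the square and the triangular lattice it vanishes exactly at the Kosterlitz--Thouless temperature. The proof separates the few dislocations that carry the macroscopic density from the extensive number of thermal dipoles around them.
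\end{abstract}

\section{Introduction}

Continuum theories of plasticity replace a large number of dislocations by a density, and assign an energy to this density. For straight edge dislocations such energies have been derived from the interaction of individual dislocations by $\Gamma$-convergence. These derivations are athermal. In a crystal at positive temperature, however, the position of each dislocation carries entropy, and thermal agitation creates dipoles in numbers proportional to the area. It is then not clear which continuum energy is the right one, or whether a theory of plasticity emerges at all.

In this paper we answer this question for the multiple-slip model of \cite{vM19} in thermal equilibrium and at low activity. Below an explicit temperature we obtain strain-gradient plasticity, with a defect energy that depends on the temperature. At this temperature the defect energy degenerates.

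\subsection{Formal setup for edge dislocations}

Let $\cB=-\cB\subset\R^2$ be a finite set of Burgers vectors which generates a lattice $\Lambda$, and let $\mathsf b$ be the length of the shortest non-zero vectors of $\Lambda$. A configuration of dislocations is a measure $q=\sum_i b_i\delta_{x_i}$ with $b_i\in\cB$. We call a vector-valued measure \emph{neutral} if its total mass is zero. In an isotropic medium the interaction potential is \cite{HL82}
\begin{equation*}
 V(x;b,b')=-b\cdot b'\log|x|-\Big(b^\perp\cdot\frac x{|x|}\Big)\Big(b'^\perp\cdot\frac x{|x|}\Big),
 \qquad b^\perp=(b_2,-b_1),
\end{equation*}
and the elastic energy of a neutral density $\rho$ of Burgers vectors is
\begin{equation}\label{E:V}
 E(\rho)=\iint V\big(x-y;\rho(x),\rho(y)\big)\,dx\,dy .
\end{equation}
Non-neutral densities have infinite energy. In our units the two-dimensional Young modulus is $Y=8\pi$, and Boltzmann's constant is $1$.

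\subsection{The Gibbs measure of the regularised energy}

We smear out each core by a kernel $\varphi_\delta=\delta^{-2}\varphi(\cdot/\delta)$ of arbitrary shape, and we set
\[ N:=\log(1/\delta). \]
A dislocation with Burgers vector $\xi$ then has self-energy $|\xi|^2N+O(1)$. The cores are confined to a domain $\Omega$, so that their centres lie in $\Omega_\delta:=\{x:B(x,\delta)\subset\Omega\}$. Let $\pi$ be the law of $q$ when, for each $b\in\cB$ independently, the dislocations with Burgers vector $b$ form a Poisson process on $\Omega_\delta$ with intensity $z\delta^{-2}$. The \emph{activity} $z$ accounts for the core energy. The Gibbs measure at temperature $T>0$ is
\begin{equation}\label{Gibbs}
 \Prob(dq)\propto e^{-E(\varphi_\delta*q)/T}\,\pi(dq).
\end{equation}
The macroscopic variable is the rescaled net Burgers density
\[ \kappa_\delta:=\frac1N\,\varphi_\delta*q . \]
A value of $\kappa_\delta$ of order one requires about $N$ unpaired dislocations. Their interaction energy, their self-energy and their entropy are all of order $N^2$. This is the critical regime of \cite{GLP10}, and it lies outside the range of \cite{vM19}.

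\subsection{Main result: the limit $\delta\to0$}

The known results closest to ours fall into three groups:
\begin{itemize}
\item[-] $\Gamma$-limits for edge dislocations at zero temperature. Strain-gradient plasticity is derived in \cite{GLP10} for well-separated dislocations, and in \cite{MSZ14} for nonlinear elasticity. The separation is removed in \cite{DLGP12} for boundedly many dislocations and in \cite{Gin19} for the critical regime. General regularisations are treated in \cite{vM19} when the self-energy is negligible;
\item[-] Gibbs measures for dislocations. Long-range order at low temperature is proved in three dimensions in \cite{BCH19,GT22}, and \cite{GT22} asks for a thermal theory of dislocations as a basis for plasticity. In two dimensions, physical arguments predict that dislocations unbind at a positive temperature \cite{KT73,NH79,You79};
\item[-] the scalar Coulomb gas and the related height models. Charges are bound at low temperature \cite{FS81}, and at small activity up to the predicted threshold \cite{MK91,Fal12}. Gaussian scaling limits for the discrete Gaussian model are obtained in \cite{BPR24,Ope26}. The large deviation results of \cite{LSZ17,BS25} for the two-component plasma have a speed equal to the number of particles.
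\end{itemize}
To our knowledge, no plasticity functional has been derived from a Gibbs measure of dislocations, and the analogue of our result is new even for the scalar Coulomb gas.

\subsubsection{The limit functional}

We assume that $z\to0$ and $|\log z|/N\to\gamma\ge0$. The main case is $\gamma=0$, which allows $z$ to decay arbitrarily slowly. Let
\[ T_c:=\frac{\mathsf b^2}2 , \]
which in physical units is the Kosterlitz--Thouless temperature $Y\mathsf b^2/16\pi$. Let $|\xi|_\cB$ be the least number of elements of $\cB$ with sum $\xi$. For $T<T_c$ we set
\begin{align}
 e_T(\xi)&:=|\xi|^2-2T+\gamma T|\xi|_\cB>0 \qquad(\xi\in\Lambda\setminus\{0\}), \label{eT}\\
 \psi_T(v)&:=\min\Big\{\sum_i\lambda_ie_T(\eta_i):\ \lambda_i\ge0,\ \eta_i\in\Lambda\setminus\{0\},\ \sum_i\lambda_i\eta_i=v\Big\}. \notag
\end{align}
Theorem \ref{t} states that, in the sense of large deviations,
\begin{equation}\label{IT}
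 \Prob(\kappa_\delta\approx\kappa)\approx e^{-N^2I_T(\kappa)/T},\qquad
 I_T(\kappa):=E(\kappa)+\int\psi_T\Big(\frac{d\kappa}{d|\kappa|}\Big)\,d|\kappa| .
\end{equation}
For $T=0$, the functional $I_T$ is the energy of \cite{GLP10} in the plane, minimised over the strain field. The term $-2T$ in \eqref{eT} is the entropy of the $\delta^{-2}$ positions available to one dislocation.

The second term of $I_T$ is positively $1$-homogeneous. Hence an applied stress creates no macroscopic dislocation density until it reaches a yield threshold (Corollary \ref{c}). For example, for the lattice $\Z^2$, $\gamma=0$ and a square sample of side $d$, the yield stress in shear is
\begin{equation}\label{yield}
 \frac{2N}{d}\,(1-2T).
\end{equation}

\subsubsection{The key step: bound and free dislocations}

Formula \eqref{eT} is what the energy--entropy argument of \cite{KT73} suggests for a single dislocation in an empty crystal. The difficulty is that the crystal is not empty. When $\gamma=0$, the $O(N)$ dislocations that carry $\kappa$ are hidden among $\delta^{-2+o(1)}$ thermal ones, which form neutral clusters on many length scales and interact at long range. The total energy is of that larger order too, whereas \eqref{IT} requires an accuracy of $o(N^2)$.

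We split each configuration by a randomised rule into neutral \emph{bound} blocks and one \emph{free} block. The randomisation is tuned so that the conditional Gibbs weight, given the blocks, is a positive definite function. This yields a Peierls-type bound (Proposition \ref{p:del}): the free block is at most as likely as it would be in an empty crystal with slightly smaller elastic moduli. The bound blocks turn out to be invisible at speed $N^2$. What remains is a deterministic lower bound for energy minus entropy, which we prove by duality.

\subsection{Comments and outlook}

\emph{The role of the activity}.
We need $z\to0$. For fixed $z>0$ the thermal dipoles are expected to renormalise the elastic moduli, and we do not identify the limit in that case. Since $z$ may decay arbitrarily slowly, a diagonal argument shows that Corollary \ref{c}, with $\gamma=0$, holds for fixed $z$ up to an error which vanishes as $z\to0$.
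\smallskip

\emph{Comparison with \cite{GLP10} and \cite{Gin19}}.
In these papers the energy bound limits the number of relevant dislocations, and compactness holds in a space of measures or in the flat norm. Here the number of dislocations can be a power of $1/\delta$, and $\kappa_\delta$ stays bounded only as a distribution, through cancellations. We use neither a ball construction nor Korn's inequality. On the other hand, those papers include boundary effects, which we do not.
\smallskip

\emph{Comparison with \cite{vM19}}.
That paper obtains the limit $E$ when the self-energy is negligible, and asks what happens otherwise. For regularisation by mollification, Theorem \ref{t} answers the question in the critical regime and at positive temperature. The limit is again independent of the kernel $\varphi$. Moreover, for $T\ge T_c$ entropy compensates the self-energy, and the functional $E$ reappears (Corollary \ref{c}(ii)).
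\smallskip

\emph{Comparison with \cite{FS81} and \cite{MK91}}.
Three ideas in Section \ref{s:dec} go back to Fr\"ohlich and Spencer: grouping charges into isolated neutral clusters, counting clusters scale by scale, and extracting self-energies with test functions that are flattened near smaller clusters. That the scheme can reach the sharp temperature was shown for the scalar gas by Marchetti and Klein. We replace their trigonometric expansion by a coupling in the spirit of \cite{ES88}. It keeps the actual dislocations in view and gives bounds from both sides on the law of the free ones.
\smallskip

\emph{Equilibrium versus dynamics}.
The measure \eqref{Gibbs} allows for nucleation and climb. Thus \eqref{yield} is an equilibrium threshold. We make no statement on hysteresis or on the time needed to reach equilibrium.
\medskip

Section \ref{s:t} contains the precise statements and the proof of Corollary \ref{c}. In Section \ref{s:dec} we construct the decomposition into blocks, and in Section \ref{s:pf} we prove Theorem \ref{t}. Section \ref{s:ex} describes the yield polygon for specific lattices. The elastic estimate behind the decomposition is proved in Appendix \ref{app}.

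\section{The continuum limit}\label{s:t}

\begin{ass}[Setting]\label{a}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item $\Omega\subset\R^2$ is open, bounded and convex.
\item $\cB=-\cB\subset\R^2\setminus\{0\}$ is finite and generates a lattice $\Lambda$ of rank two.
\item $\varphi$ is bounded, measurable, supported in $B(0,1)$, and $\int\varphi=1$.
\item $z=z_\delta\to0$ and $|\log z|/N\to\gamma\in[0,\infty)$ as $\delta\to0$.
\end{enumerate}
\end{ass}

\paragraph{Rewriting the energy}
Let $\nabla^\perp=(\partial_2,-\partial_1)$. For $\chi\in H^2_{\rm loc}(\R^2)$ we set $\|\chi\|^2:=\frac1{16\pi}\int|\nabla^2\chi|^2$. For a compactly supported distribution $\rho$ with values in $\R^2$ we define
\begin{equation}\label{E:dual}
 E(\rho):=\sup_{\chi\in C_c^\infty}\Big\{\langle\rho,\nabla^\perp\chi\rangle-\|\chi\|^2\Big\}
 =\frac1\pi\int_{\R^2}\frac{|k^\perp\cdot\widehat\rho(k)|^2}{|k|^4}\,dk .
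\end{equation}
Thus $E$ is a non-negative quadratic form. It is invariant under mass-preserving dilations, and infinite unless $\rho$ is neutral. Suppose that $\rho$ is a bounded neutral function. Since $\frac1{8\pi}|x|^2\log|x|$ is the fundamental solution of $\Delta^2$, \eqref{E:dual} agrees with \eqref{E:V}. Every $\chi$ with $\|\chi\|<\infty$ is then admissible in \eqref{E:dual}. The supremum is attained at the Airy stress function $\chi_\rho$, which is biharmonic outside $\supp\rho$ and satisfies
\[ \|\chi_\rho\|^2=\tfrac12\langle\rho,\nabla^\perp\chi_\rho\rangle=E(\rho). \]

\paragraph{The topology and the rate function}
We regard $\kappa_\delta$ as an element of the Hilbert space
\[ \cX:=\{\kappa\in H^{-4}(\R^2;\R^2):\supp\kappa\subset\overline\Omega\}. \]
We define $I_T$ on $\cX$ by \eqref{IT} if $\kappa$ is a finite measure, and as $+\infty$ otherwise. The unit ball of $\psi_T$ is the convex hull of the points $\xi/e_T(\xi)$. These accumulate only at $0$, so $\psi_T$ is a norm whose unit ball is a polygon. Its polar is the \emph{yield polygon}
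\[ P_T:=\{g\in\R^2:\ g\cdot\xi\le e_T(\xi)\text{ for all }\xi\in\Lambda\setminus\{0\}\}. \]
Consequently,
\begin{equation}\label{I:dual}
 I_T(\kappa)=\sup\Big\{\langle\kappa,g+\nabla^\perp\chi\rangle-\|\chi\|^2:\ \chi\in C_c^\infty,\ g\in C_c^\infty(\R^2;\operatorname{int}P_T)\Big\}.
\end{equation}
Hence $I_T$ is lower semicontinuous, and its sublevel sets are compact.

We will use the following approximation. By contracting towards a point of $\Omega$ and mollifying with a non-negative kernel, every $\kappa\in\cX$ is a limit of elements of $C_c^\infty(\Omega;\R^2)$ for which neither term of $I_T$ is larger.

\paragraph{The main result}

\begin{thm}[Large deviation principle]\label{t}
Let Assumption \ref{a} hold and let $0<T<T_c$. Then, for every closed set $F\subset\cX$ and every open set $U\subset\cX$,
\begin{align}
 \limsup_{\delta\to0}\frac T{N^2}\log\Prob(\kappa_\delta\in F)&\le-\inf_FI_T, \label{t:up}\\
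 \liminf_{\delta\to0}\frac T{N^2}\log\Prob(\kappa_\delta\in U)&\ge-\inf_UI_T. \label{t:low}
\end{align}
\end{thm}

\paragraph{Response to an applied stress}
Fix $\chi\in C_c^\infty(\R^2)$ and let $f=\nabla^\perp\chi$. An applied stress with Airy function $N\chi$ adds the term $-N^2\langle\kappa_\delta,f\rangle$ to the energy. It lowers the free energy by $N^2\cF_{\delta,T}$, where
\[ \cF_{\delta,T}:=\frac T{N^2}\log\Ex\exp\Big(\frac{N^2}T\langle\kappa_\delta,f\rangle\Big). \]

\begin{cor}[Yield criterion]\label{c}
Let Assumption \ref{a} hold.
\begin{enumerate}[label=(\roman*)]
\item If $T<T_c$, then $\cF_{\delta,T}\to\cF_T:=\sup_{\cX}\{\langle\kappa,f\rangle-I_T(\kappa)\}$. Moreover, $\cF_T=0$ if and only if $f(\Omega)\subset c+P_T$ for some $c\in\R^2$.
\item If $T\ge T_c$, $\gamma=0$ and the shortest vectors of $\Lambda$ span $\R^2$, then $\cF_{\delta,T}\to\cF_*:=\sup_\cX\{\langle\kappa,f\rangle-E(\kappa)\}$.
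\end{enumerate}
\end{cor}

\begin{proof}
We start with a correlation inequality of Ginibre type \cite{Gin70,FP78}. By \eqref{E:dual}, $\cF_*<\infty$. The expression
\[ Q(q,t):=E(\varphi_\delta*q)-t\langle\varphi_\delta*q,f\rangle+t^2\cF_* \]
is a non-negative quadratic form, which is finite for neutral $q$. Let $Z_T(t):=\int e^{-Q(q,t)/T}d\pi$. Then $Z_T(N)/Z_T(0)=\exp(\frac{N^2}T(\cF_{\delta,T}-\cF_*))$. We claim that this ratio is non-decreasing in $T$.

Let $T'<T$. On neutral configurations, $W:=e^{-(1/T'-1/T)Q}$ is the mean of $\cos\Theta$ for a Gaussian process $\Theta$ which is linear in $(q,t)$. Take $q,q'$ independent with law $\pi$, and let $u=q+q'$ and $v=q-q'$. Then $Z_T(t)Z_{T'}(0)-Z_T(0)Z_{T'}(t)$ is the mean of
\[ e^{-(Q(q,t)+Q(q',0))/T}\big(W(q',0)-W(q,t)\big). \]
By the parallelogram law, this is also the mean of $2h(u)h(v)$, where $h(u)=e^{-Q(u,t)/2T}\sin\frac12\Theta(u,t)$ for neutral $u$, and $h(u)=0$ otherwise. Condition on $\Theta$, on the positions of all dislocations of $q$ and $q'$, and on their Burgers vectors up to sign. Then $u$ and $v$ are independent and identically distributed. Hence the mean is non-negative, which proves the claim. The ratio tends to $1$ as $T\to\infty$, and therefore
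\begin{equation}\label{mono}
 0\le\frac{\cF_*-\cF_{\delta,T}}T\le\frac{\cF_*-\cF_{\delta,T'}}{T'}\qquad\text{for }T'<T .
\end{equation}

\emph{Part (i)}. The first inequality in \eqref{mono}, applied to $2f$, is the moment condition in Varadhan's lemma \cite[Thm.~4.3.1]{DZ98}. With Theorem \ref{t} we obtain $\cF_{\delta,T}\to\cF_T$.

If $f(\Omega)\subset c+P_T$ and $I_T(\kappa)<\infty$, then $\langle\kappa,f\rangle=\langle\kappa,f-c\rangle\le I_T(\kappa)$, and thus $\cF_T=0$. If there is no such $c$, then finitely many of the polygons $f(x)-P_T$ with $x\in\Omega$ have empty intersection. Farkas' lemma provides $x_i\in\Omega$, $\eta_i\in\Lambda\setminus\{0\}$ and $\lambda_i\ge0$ with
\[ \sum_i\lambda_i\eta_i=0,\qquad\sum_i\lambda_i\big(\eta_i\cdot f(x_i)-e_T(\eta_i)\big)>0 . \]
A small multiple of a mollification of $\sum_i\lambda_i\eta_i\delta_{x_i}$ shows that $\cF_T>0$.

\emph{Part (ii)}. As $T'\uparrow T_c$ we have $\psi_{T'}\to0$ locally uniformly. Since smooth $\kappa$ suffice in the definition of $\cF_*$, it follows that $\cF_{T'}\to\cF_*$. We conclude by letting first $\delta\to0$ and then $T'\uparrow T_c$ in \eqref{mono}.
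\end{proof}

\section{Separating bound from free dislocations}\label{s:dec}

From here on $T<T_c$, and lengths are measured in units of $\delta$. This does not change $E$. The cores now have radius $1$, and a function $g$ of the macroscopic variable appears as $g(\delta\,\cdot)$.

Let $\alpha:=1+\mathsf b^2/2T$, so that $2<\alpha<\mathsf b^2/T$. Let $\e>0$ be any number with
\begin{equation}\label{eps}
 2+2\e<\alpha,\qquad(1-\e)^3\mathsf b^2>\alpha T .
\end{equation}
We take $M$ large depending on $\e$, and then $\delta$ small. Constants $c,C>0$ may depend on $\e$ and $M$, but not on $\delta$ or on the levels below. The length scales are
\[ \ell_0:=10,\qquad\ell_{j+1}:=M_j\ell_j,\qquad M_j:=(M+j)^2 . \]
Let $K$ be the largest integer with $\ell_K\le\delta^{-1}N^{-3}$. Then
\begin{equation}\label{K}
 K\le N,\qquad\log M_K\le C\log N,\qquad N-C\log N\le\sum_{j<K}\log M_j\le N .
\end{equation}

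\subsection{Clusters and their entropy}

Let $A\subset\Z^2$ be finite and $j\ge0$. A \emph{$j$-cluster} of $A$ is a non-empty set $G\subset A$ with
\[ \diam G\le\ell_j,\qquad\dist(G,A\setminus G)>\ell_{j+1}/10 . \]
Distinct $j$-clusters are disjoint, and we denote their number by $t_j(A)$. Let $\cN_{-1}:=A$. For $j\ge0$, let $\cN_j=\cN_j(A)$ be a maximal subset of $\cN_{j-1}$ with mutual distances larger than $\ell_j$, chosen by a fixed rule. Every point of $A$ is within distance $2\ell_j$ of $\cN_j$. We set
\[ n_j:=|\cN_j|,\qquad\cS_k(A):=\sum_{0\le j<k}n_j\log M_j . \]

\begin{lem}[Counting]\label{l:count}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Each $j$-cluster contains exactly one point of $\cN_j$, and $n_j-t_j\le10(n_{j-1}-n_{j+1})$.
\item For each $\eta>0$ there is $C_\eta$ such that $\sum_{j<k}t_j\log M_j\ge(1-\eta)\cS_k(A)-C_\eta|A|$.
\item There are $\alpha_1>2$ and $y_0>0$ with the following property. For $0<y\le y_0$ let $\mathsf v_k(A):=y^{|A|}\prod_{j<k}M_j^{-(2+\e)t_j(A)}$. Then, for all $k\ge0$, $a\in\Z^2$ and finite $\cV\subset\Z^2$,
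\[ \sum_{A:\,\cN_k(A)=\{a\}}\mathsf v_k(A)\le Cy\,\ell_k^{-\alpha_1},\qquad
 \sum_{A\subset\cV}\mathsf v_k(A)\le\exp\big(Cy\,|\cV|\,\ell_k^{-\alpha_1}\big). \]
\end{enumerate}
\end{lem}

\begin{proof}
(i) The first statement follows from $2\ell_j<\ell_{j+1}/10$. Suppose that $a\in\cN_{j+1}$ has no other point of $\cN_{j-1}$ within distance $\ell_{j+1}$. Then all points of $A\cap B(a,\ell_{j+1}/2)$ are within distance $2\ell_{j-1}$ of $a$ (for $j=0$, the only such point is $a$). Hence they form a $j$-cluster. A point of $\cN_{j-1}\setminus\cN_{j+1}$ is within distance $\ell_{j+1}$ of at most $9$ points of $\cN_{j+1}$. Thus $t_j\ge n_{j+1}-9(n_{j-1}-n_{j+1})$, which gives (i).

(ii) For $a\in A$ let $h(a)$ be the first $j\ge0$ with $a\notin\cN_j$, or $k$ if that is smaller. Then
\[ \cS_k(A)=\sum_{a\in A}\log\frac{\ell_{h(a)}}{\ell_0},\qquad
 \sum_{j<k}(n_{j-1}-n_{j+1})\log M_j\le2\sum_{a\in A}\log M_{h(a)} . \]
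We conclude by (i) and the bound $20\log M_h\le\eta\log(\ell_h/\ell_0)+C_\eta$.

(iii) Choose $\eta$ such that $\alpha_1:=(1-\eta)(2+\e)>2$. By (ii), $\mathsf v_k(A)\le\prod_{a\in A}Cy\,\ell_{h(a)}^{-\alpha_1}$. Each $a\notin\cN_k$ has a parent in $\cN_{h(a)}$ at distance at most $\ell_{h(a)}$. This makes $A$ the vertex set of a forest with roots $\cN_k$. Summing over the label $h$ and the position of one child gives at most $\sum_h9\ell_h^2\,Cy\,\ell_h^{-\alpha_1}\le C'y$. Let $\Sigma_d$ be the total weight of the trees of depth at most $d$ with a given root, not counting the factor of the root. Then $\Sigma_0=1$ and $\Sigma_{d+1}\le\exp(C'y\Sigma_d)$, so $\Sigma_d\le2$ if $y$ is small. Each root carries the factor $Cy\,\ell_k^{-\alpha_1}$, and both bounds follow.
\end{proof}

\subsection{The decomposition into blocks}

\paragraph{Templates and spins}
Let $\cV$ be the set of $a\in\Z^2$ for which the cell $Q_a:=(a+[0,1)^2)\cap\delta^{-1}\Omega_\delta$ has positive area. Then $|\cV|\le C\delta^{-2}$, and the cores of the dislocations in $Q_a$ lie in $B(a,3)$. Let $\lambda_a$ be the law under $\pi$ of $q|_{Q_a}$, conditioned to be non-zero, and let $\lambda:=\bigotimes_a\lambda_a$. If $\#q_a$ denotes the number of dislocations in $q_a$, then
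\begin{equation}\label{tail}
 \lambda_a(\#q_a=n)\le(|\cB|z)^{n-1}.
\end{equation}
Since $\lambda_a$ is symmetric, we can write $q=\sum_as_aq_a$ with \emph{templates} $q_a$ and \emph{spins} $s_a\in\{0,\pm1\}$, whose joint law is proportional to
\[ \lambda(d(q_a))\,e^{-H(s)}\prod_a\zeta_a^{|s_a|},\qquad
 H(s):=\frac1TE\Big(\varphi*\sum_as_aq_a\Big). \]
Here $\zeta_a:=\frac12(e^{|\cB|z|Q_a|}-1)\le|\cB|z$. For fixed templates, $H$ is a quadratic form on $\Z^\cV$. The net Burgers vector of a set $G\subset\cV$ is $m_G(s):=\sum_{a\in G}s_aq_a(\R^2)\in\Lambda$.

\paragraph{The randomised rule}
Let $p:=4|\cB|z$ and $p_j:=M_j^{-\alpha}$. Given the templates and the spins, we construct sets $A_0\supset\dots\supset A_K$ using independent coins.
\begin{itemize}
\item[-] $A_0$ contains every $a$ with $s_a\ne0$, and every other $a\in\cV$ with probability $p$.
\item[-] For $j<K$, every $j$-cluster $G$ of $A_j$ with $m_G(s)=0$ is removed with probability $1-p_j$. What remains is $A_{j+1}$.
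\end{itemize}
A cluster $D$ removed in step $j$ is a \emph{bound block} of level $k(D)=j$. The set $A_K$, which may be empty, is the \emph{free block}, and its level is $K$. We regard the level as part of the data of a block. The outcome is the family $\omega$ of all blocks. Accordingly we split $\kappa_\delta=\kb+\kf$ into the contributions of the bound blocks and of the free block.

We call a family \emph{admissible} if it has exactly one free block, if $\diam D\le\ell_{k(D)}$ for its bound blocks, and if
\begin{equation}\label{sep}
 \dist(D,D')>\tfrac1{10}\,\ell_{\min\{k(D),k(D')\}+1}\qquad\text{for all distinct blocks }D,D' .
\end{equation}
Every outcome is admissible. For an admissible family, $A_j$ is the union of the blocks of level at least $j$. By \eqref{sep}, the $j$-clusters of $A_j$ are precisely the $j$-clusters of these blocks, taken one block at a time. We write $(j,G)\prec D$ if $j<k(D)$ and $G$ is a $j$-cluster of $D$. These are the clusters that were not removed. Let
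\[ \Gamma_\omega:=\{s\in\Z^\cV:\ s=0\text{ outside the blocks of }\omega,\ m_D(s)=0\text{ for all }D\in\omega\}. \]
The free block is neutral too, because $H(s)=\infty$ otherwise. Multiplying the probabilities of all coins, we find that the joint law of templates, spins and outcome is
\begin{equation}\label{joint}
 Z^{-1}\,\lambda(d(q_a))\,e^{-H(s)}\prod_{D\in\omega}W_D(s),\qquad\omega\text{ admissible},\quad s\in\Gamma_\omega,
\end{equation}
where $Z$ is a normalisation constant and
\[ W_D(s):=c_D\,u^{|D|}\prod_{a\in D}w_a(s_a)\prod_{(j,G)\prec D}p_j^{\mathbf 1(m_G(s)=0)} . \]
Here $c_D=1-p_{k(D)}$ for bound blocks, $c_D=1$ for the free block, and $u:=p/(1-p)\le Cz$. Further, $w_a(0)=1$, $w_a(\pm1)=\zeta_a/p\le\frac14$, and $w_a=0$ elsewhere. We set
\[ \sZ(\omega):=\sum_{s\in\Gamma_\omega}e^{-H(s)}\prod_{D\in\omega}W_D(s). \]
This number depends only on the templates in the blocks of $\omega$, and $Z=\sum_\omega\int\sZ(\omega)\,d\lambda$.

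\subsection{Deleting blocks}

The self-energy stored inside a block is measured by
\[ H_D(s):=\frac{1-\e}T\sum_{(j,G)\prec D}|m_G(s)|^2\log M_j . \]
The next result is proved in Appendix \ref{app}.

\begin{prop}[Energy of the blocks]\label{p:en}
Let $\omega$ be admissible with free block $A$. For all templates and all $s\in\Gamma_\omega$,
\begin{align}
 H(s)&\ge\sum_{D\in\omega}H_D(s), \label{en:a}\\
 H(s)&\ge\sum_{D\in\omega\text{ bound}}H_D(s)+(1-\e)H(s|_A). \label{en:b}
\end{align}
\end{prop}

For $\cD\subset\omega$, let $\omega\setminus\cD$ be the family with the blocks of $\cD$ deleted. A deleted free block is replaced by the empty set, so $\omega\setminus\cD$ is admissible. We define
\[ \sw(D):=(2u)^{|D|}\prod_{j<k(D)}p_j^{t_j(D)} . \]

\begin{prop}[Peierls bound]\label{p:del}
Let $\omega$ be admissible and $\cD\subset\omega$. For all templates,
\begin{equation}\label{del:a}
 \sZ(\omega)\le\sZ(\omega\setminus\cD)\prod_{D\in\cD}\sw(D).
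\end{equation}
Moreover, the joint law of the free block $A$, its spins $\sigma$ and its templates is bounded from above by the measure
\begin{equation}\label{del:b}
 e^{-(1-\e)H(\sigma)}\,W_A(\sigma)\prod_{a\in A}\lambda_a(dq_a).
\end{equation}
\end{prop}

\begin{proof}
Let $v_j(0):=1$ and $v_j(m):=M_j^{\alpha-(1-\e)|m|^2/T}$ for $m\in\Lambda\setminus\{0\}$. By \eqref{eps}, $\sum_{m\ne0}v_j(m)\le1$ when $M$ is large. Hence $v_j$ is positive definite on $\Lambda$. We have
\begin{equation}\label{W:v}
 W_D(s)=c_D\,u^{|D|}\prod_{j<k(D)}p_j^{t_j(D)}\cdot e^{H_D(s)}\prod_{a\in D}w_a(s_a)\prod_{(j,G)\prec D}v_j(m_G(s)).
\end{equation}
Let $\omega':=\omega\setminus\cD$. Fix spins $\sigma$ on the blocks of $\cD$ such that each of these blocks is neutral, and let $B:=\sum_{D\in\cD}H_D(\sigma)$. By \eqref{en:a}, the quadratic form
\[ Q(s,t):=H(s+t\sigma)-\sum_{D\in\omega'}H_D(s)-t^2B \]
is non-negative on the group $\Gamma_{\omega'}\times\Z$. Thus $e^{-Q}$ is positive definite on this group, and so is its extension by zero to $\Z^\cV\times\Z$. By Herglotz's theorem there is a finite positive measure $\nu$ on the dual torus such that
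\begin{equation}\label{herg}
 \mathbf 1_{\Gamma_{\omega'}}(s)\,e^{-Q(s,t)}\prod_{D\in\omega'}\prod_{(j,G)\prec D}v_j(m_G(s))=\int e^{i(\vartheta\cdot s+\vartheta_0t)}\,d\nu(\vartheta,\vartheta_0).
\end{equation}
We multiply by $\prod_aw_a(s_a)$, with $a$ running over the blocks of $\omega'$, and sum over these spins. The right-hand side becomes
\[ \int e^{i\vartheta_0t}\prod_a(1+r_a\cos\vartheta_a)\,d\nu,\qquad r_a:=2w_a(1)\le\tfrac12 . \]
Since the product is positive, this is largest at $t=0$. Comparing $t=1$ with $t=0$ and using \eqref{W:v}, we obtain
\begin{equation}\label{shift}
 \sum_{s\in\Gamma_{\omega'}}e^{-H(s+\sigma)}\prod_{D\in\omega'}W_D(s)\le e^{-B}\,\sZ(\omega').
\end{equation}
Now multiply by $\prod_{D\in\cD}W_D(\sigma)$ and sum over $\sigma$. By \eqref{W:v}, $v_j\le1$ and $\sum_nw_a(n)\le2$, this gives \eqref{del:a}.

If $\cD=\{A\}$, then \eqref{en:b} shows that \eqref{shift} also holds with $B=(1-\e)H(\sigma)$. Summing over $\omega'$ and integrating over the templates outside $A$ gives \eqref{del:b}.
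\end{proof}

A bound block $D$ of level $k$ has $|\cN_k(D)|=1$, and we denote this point by $x_D$. Since $\alpha>2+\e$, $z\to0$ and $|\cV|\ell_K^{-\alpha_1}\to0$, Lemma \ref{l:count}(iii) yields, for any fixed $L\ge1$ and small $\delta$,
\begin{equation}\label{sums}
 \sum_{\substack{D\text{ bound}\\k(D)=k,\ x_D=a}}L^{|D|}\,\sw(D)\le C_L\,z\,\ell_k^{-\alpha_1},\qquad
 \sum_{A\text{ free}}\sw(A)\le2 .
\end{equation}

\subsection{The bound blocks are negligible}

\begin{prop}[Bound part]\label{p:bound}
For every $\eta>0$, $\ \lim_{\delta\to0}N^{-2}\log\Prob(\|\kb\|_\cX>\eta)=-\infty$.
\end{prop}

\begin{proof}
Fix $\tau>0$ and a $1$-Lipschitz function $f:\R^2\to\R^2$. Since the blocks are neutral, $\tau N^2\langle\kb,f\rangle=\sum_as_aX_a$, where
\[ X_a:=\tau N\big\langle\varphi*q_a,\,f(\delta\,\cdot)-f(\delta x_D)\big\rangle \]
if $a$ lies in the bound block $D$, and $X_a:=0$ otherwise. For a block of level $k$ we have $|X_a|\le\beta_k\#q_a$, with $\beta_k:=C\tau N\delta\ell_k$. By the choice of $K$, $\beta_k\le1$ for small $\delta$.

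We condition on $\omega$ and the templates, and use \eqref{herg} with $\cD=\emptyset$ and $t=0$. Inserting the factor $e^{\sum s_aX_a}$ replaces $\vartheta_a$ by $\vartheta_a-iX_a$. For $0\le r\le\frac12$,
\[ \frac{|1+r\cos(\vartheta-iX)|^2}{(1+r\cos\vartheta)^2}\le\cosh^2X+\sinh^2X=\cosh2X . \]
Hence, with $\#_D:=\sum_{a\in D}\#q_a$, the conditional mean of $e^{\sum s_aX_a}$ is at most
\[ \prod_{D\text{ bound}}\cosh\big(2\beta_{k(D)}\#_D\big)\le\prod_{D\text{ bound}}\big(1+\beta_{k(D)}^2e^{2\#_D}\big). \]
We expand this product over subfamilies $\cD\subset\omega$ and apply \eqref{del:a}. The factor $\sZ(\omega\setminus\cD)$ does not depend on the templates in $\cD$, and $\int e^{2\#_D}d\lambda\le C^{|D|}$ by \eqref{tail}. With \eqref{sums} we find
\begin{equation}\label{mgf}
 \log\Ex\,e^{\tau N^2\langle\kb,f\rangle}\le\sum_{D\text{ bound}}\beta_{k(D)}^2C^{|D|}\sw(D)
 \le Cz|\cV|\sum_k\beta_k^2\ell_k^{-\alpha_1}\le Cz\tau^2N^2 .
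\end{equation}

Next we expand in a Fourier series on a square containing $\overline\Omega$ in its interior. Since $\sum_{n\in\Z^2}(1+|n|)^{-3}<\infty$, there are $1$-Lipschitz functions $f_l$ and weights $\mu_l\ge0$ with sum $1$ such that $\|\kappa\|_\cX\le C_0\sum_l\mu_l|\langle\kappa,f_l\rangle|$ on $\cX$. By Jensen's inequality and \eqref{mgf},
\[ \Prob(\|\kb\|_\cX>\eta)\le2\exp\big(-\tau\eta N^2/C_0+Cz\tau^2N^2\big). \]
We let $\delta\to0$, so that $z\to0$, and then $\tau\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{t}}\label{s:pf}

\subsection{The upper bound}

Let $A$ be the free block, let $\sigma$ be its spins, and set $\rho:=\varphi*\sum_{a\in A}\sigma_aq_a$. We abbreviate $m_G=m_G(\sigma)$ and note that $\#_A\ge|A|$. The discrete free energy of $A$ is
\[ J:=(1-\e)E(\rho)+T\sum_{(j,G)\prec A}\big(\alpha\mathbf 1(m_G=0)-2-\e\big)\log M_j+\big(1+(1-\e)\gamma TN\big)\#_A . \]
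By \eqref{tail} and Assumption \ref{a}(iv),
\[ y:=\max_a\ 2u\int e^{(1/T+(1-\e)\gamma N)\#q_a}\,d\lambda_a\to0 . \]
Therefore \eqref{del:b} and Lemma \ref{l:count}(iii) give
\begin{equation}\label{J:exp}
 \Ex\,e^{J/T}\le\sum_{A\subset\cV}y^{|A|}\prod_{j<K}M_j^{-(2+\e)t_j(A)}\le2 .
\end{equation}
It remains to bound $J$ from below. This step is deterministic. For $m\in\Lambda\setminus\{0\}$ let
\[ e^\e_T(m):=(1-\e)^2|m|^2-(2+\e)T+(1-\e)\gamma T|m|_\cB . \]
By \eqref{eps}, $e_T^\e(m)\ge c|m|^2$.

\begin{prop}[Lower bound on $J$]\label{p:J}
Fix $R>0$ and $\chi\in C_c^\infty(\R^2)$. For small $\delta$ and on the set $\{J\le RN^2\}$, $\kf$ is bounded in the dual of $C^1_b(\R^2;\R^2)$ by a constant independent of $\delta$. Moreover, let $g\in C^1_b(\R^2;\R^2)$ satisfy
\begin{equation}\label{g}
 m\cdot g(x)\le e_T^\e(m)\qquad\text{for all }x\in\R^2,\ m\in\Lambda\setminus\{0\}.
\end{equation}
Then, uniformly on $\{J\le RN^2\}$,
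\begin{equation}\label{J:low}
 \frac J{N^2}\ge\langle\kf,g\rangle+(1-\e)\big(\langle\kf,\nabla^\perp\chi\rangle-\|\chi\|^2\big)-o(1).
\end{equation}
\end{prop}

\begin{proof}
All error terms below are uniform for $g$ in bounded subsets of $C^1_b$.

\emph{Step 1: a priori bounds}. We apply \eqref{en:a} to the family $\{A\}$. This gives
\begin{equation}\label{E:cl}
 E(\rho)\ge(1-\e)\sum_{(j,G)\prec A}|m_G|^2\log M_j .
\end{equation}
By \eqref{eps}, $(1-\e)^3|m|^2+\alpha T\mathbf 1(m=0)\ge\alpha T$ for all $m\in\Lambda$. Hence
\[ J\ge\e(1-\e)E(\rho)+\e T\sum_{j<K}t_j\log M_j+\#_A . \]
With Lemma \ref{l:count}(ii) we obtain $E(\rho)+\cS_K(A)+\#_A\le CN^2$.

\emph{Step 2: most levels are good}. Let $\mathcal U_j$ be the set of points of $\cN_j(A)$ that lie in no $j$-cluster, so that $|\mathcal U_j|=n_j-t_j$. We call a level $j<K$ \emph{good} if $|\mathcal U_j|\le N^{1/10}$. Let $k_0$ be the first level with $\log\ell_{k_0}\ge N^{19/20}$. Since $n_j$ is non-increasing, Step 1 gives $n_{k_0-1}\le CN^{21/20}$. By Lemma \ref{l:count}(i), $\sum_{j\ge k_0}|\mathcal U_j|\le20\,n_{k_0-1}$. Hence at most $CN^{19/20}$ levels $j\ge k_0$ fail to be good. With \eqref{K} it follows that
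\begin{equation}\label{good}
 N':=\sum_{j\text{ good}}\log M_j=(1-o(1))N .
\end{equation}

\emph{Step 3: test functions}. For $(j,G)\prec A$ pick $x_G\in G$, and let $\chi_{j,G}$ be the function of Lemma \ref{l:one} with centre $x_G$ and $m=m_G$. Then
\[ \langle\rho,\nabla^\perp\chi_{j,G}\rangle-\|\chi_{j,G}\|^2\ge(1-\e)|m_G|^2\log M_j . \]

The points of $A$ outside the $j$-clusters may carry large Burgers vectors, for instance when they form a wall. We treat them with a test function that does not depend on these Burgers vectors. Let $j$ be good, $d:=|\mathcal U_j|$ and $r:=\ell_{j+1}/100$. The points in question lie within distance $2\ell_j$ of $\mathcal U_j$. Take $\zeta_0\in C_c^\infty(B(0,1);[0,1])$ equal to $1$ on $B(0,\frac12)$, and set
\[ \zeta(x):=1-\prod_{a\in\mathcal U_j}\Big(1-\zeta_0\Big(\frac{x-a}r\Big)\Big). \]
In each connected component $O$ of $\bigcup_{a\in\mathcal U_j}B(a,r)$ pick a point $x_O$, and let $m_O:=m_{A\cap O}$. Define $\chi_j$ on $O$ as $\zeta$ times the affine function which vanishes at $x_O$ and whose rotated gradient $\nabla^\perp$ equals $(1-\e)^{-1}g(\delta x_O)\log M_j$. Set $\chi_j=0$ elsewhere. Then
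\[ (1-\e)\langle\rho,\nabla^\perp\chi_j\rangle=\log M_j\sum_Om_O\cdot g(\delta x_O). \]
Since $\diam O\le2rd$ and $|\nabla^i\zeta|\le C(d/r)^i$, we have $|\nabla^2\chi_j|\le Cd^3r^{-1}\log M_j$ on a set of area at most $\pi dr^2$. Hence
\[ \sum_{j\text{ good}}\|\chi_j\|^2\le CN\cdot N^{7/10}\log^2N=o(N^2). \]

The Hessians of the functions of level $j$ are supported in $\{9\ell_j\le\dist(\cdot,A)\le\ell_{j+1}/100\}$. These sets are disjoint for different $j$. Within one level the supports are disjoint because clusters are isolated. Let $\chi^{\rm mic}$ be the sum of all $\chi_{j,G}$ and all $\chi_j$. By \eqref{E:cl} and Step 1, $\|\chi^{\rm mic}\|\le CN$.

Finally, let $\chi^{\rm mac}:=N\delta^{-1}\chi(\delta\,\cdot)$, so that $\|\chi^{\rm mac}\|=N\|\chi\|$. The support of $\chi^{\rm mic}$ has area at most $\pi|A|\ell_K^2\le C\delta^{-2}N^{-4}$, and $|\nabla^2\chi^{\rm mac}|\le CN\delta$. Thus the cross term in $\|\chi^{\rm mic}+\chi^{\rm mac}\|^2$ is $O(1)$.

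\emph{Step 4: conclusion}. We insert $\chi^{\rm mic}+\chi^{\rm mac}$ in \eqref{E:dual}. We also use that $N\#_A\ge\sum_{(j,G)\prec A}|m_G|_\cB\log M_j$. In the resulting lower bound for $J$, a cluster $(j,G)$ contributes $e_T^\e(m_G)\log M_j$ if $m_G\ne0$, and $(\alpha-2-\e)T\log M_j$ otherwise. By \eqref{g}, both are at least $\max\{0,m_G\cdot g(\delta x_G)\}\log M_j$. Hence
\begin{multline*}
 J\ge\sum_{j\text{ good}}\log M_j\Big(\sum_Gm_G\cdot g(\delta x_G)+\sum_Om_O\cdot g(\delta x_O)\Big)\\
 +(1-\e)N^2\big(\langle\kf,\nabla^\perp\chi\rangle-\|\chi\|^2\big)-o(N^2).
\end{multline*}
At a good level, the sets $G$ and $A\cap O$ form a partition of $A$. The first bracket therefore equals $N\langle\kf,g\rangle$ up to an error $C\#_A\,\delta\ell_KN^{1/10}=o(1)$. This proves \eqref{J:low} with $\frac{N'}N\langle\kf,g\rangle$ in place of $\langle\kf,g\rangle$.

Condition \eqref{g} holds whenever $\|g\|_{C^1}\le c$. Taking $\chi=0$ thus gives the bound on $\kf$. By \eqref{good} we may then replace $N'/N$ by $1$.
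\end{proof}

\begin{proof}[Proof of \eqref{t:up}]
Let $0<R<\inf_FI_T$; if there is no such $R$, there is nothing to prove. Take $\kappa\in F$. By \eqref{I:dual} there are $g$ and $\chi$ with $\langle\kappa,g+\nabla^\perp\chi\rangle-\|\chi\|^2>R$. The range of $g$ is a compact subset of $\operatorname{int}P_T$, and $e_T^\e/e_T\to1$ uniformly on $\Lambda\setminus\{0\}$ as $\e\to0$. Hence we can choose $\e$ such that \eqref{g} holds and
\[ \langle\kappa,g\rangle+(1-\e)\big(\langle\kappa,\nabla^\perp\chi\rangle-\|\chi\|^2\big)>R . \]
By Proposition \ref{p:J} there is $\eta>0$ such that, for small $\delta$, $\|\kf-\kappa\|_\cX<2\eta$ implies $J>RN^2$. By \eqref{J:exp} and Proposition \ref{p:bound}, the ball $U_\kappa$ of radius $\eta$ around $\kappa$ satisfies
\begin{equation}\label{loc}
 \Prob(\kappa_\delta\in U_\kappa)\le3e^{-RN^2/T}\qquad\text{for small }\delta .
\end{equation}
This statement no longer involves $\e$.

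Now fix any $\e$. By Proposition \ref{p:J}, on $\{J\le RN^2\}$ the density $\kf$ lies in a bounded subset of $H^{-3}$, and thus in a compact set $\mathcal K\subset\cX$. We cover $F\cap\mathcal K$ by finitely many balls $U_\kappa$. The rest of $F$ has positive distance from $\mathcal K$. By \eqref{J:exp} and Proposition \ref{p:bound}, its probability obeys the bound in \eqref{loc} as well. We conclude by letting $R\uparrow\inf_FI_T$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of \eqref{t:low}]
Let $\kappa\in U$ with $I_T(\kappa)<\infty$. By the approximation in Section \ref{s:t} we may assume that $\kappa\in C_c^\infty(\Omega;\R^2)$. Fix $\e$, and fix $\eta>0$ such that $U$ contains the ball of radius $3\eta$ around $\kappa$. Since the unit ball of $\psi_T$ is a polygon, there are finitely many $\eta_i\in\Lambda\setminus\{0\}$ and bounded functions $f_i\ge0$ with
\[ \kappa=\sum_if_i\eta_i,\qquad\psi_T(\kappa)=\sum_if_i\,e_T(\eta_i). \]

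\emph{Step 1: a family of free blocks}. In macroscopic units, we choose distinct points $x_1,\dots,x_n$ of a grid $cN^{-1/2}\Z^2$ in a fixed compact subset of $\Omega$, and vectors $b_l\in\{\eta_i\}$, such that $\frac1N\sum_{b_l=\eta_i}\delta_{x_l}\rightharpoonup f_i$ for each $i$. Since $\kappa$ is neutral, $\sum_lb_l=o(N)$. By adding $o(N)$ grid points with $b_l\in\cB$ we achieve $\sum_lb_l=0$.

For each $l$ we choose a cell $a_l$ with $|\delta a_l-x_l|\le1/N$. There are at least $\delta^{-2}N^{-2}$ such cells. We give it spin $1$, and a template that consists of $|b_l|_\cB$ dislocations with net Burgers vector $b_l$. These templates have $\lambda_{a_l}$-measure at least $cz^{|b_l|_\cB-1}$. Let $A:=\{a_1,\dots,a_n\}$, with spins $\sigma$.

The points of $A$ are much further apart than $\ell_K$. Hence all clusters $(j,G)\prec A$ are singletons with $m_G\ne0$, and $W_A(\sigma)\ge(cz)^n$. For small $\delta$ we have $\|\kf-\kappa\|_\cX\le\eta$. Moreover, uniformly in all choices,
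\begin{equation}\label{rec}
 TH(\sigma)=N^2E(\kappa)+N\sum_l|b_l|^2+o(N^2).
\end{equation}
Indeed, in \eqref{E:V} each cell contributes $|b_l|^2N+O(1)$ on the diagonal, and two different cells contribute $V(x_l-x_{l'};b_l,b_{l'})+O(N^{-1/2})$. By the grid structure, the pairs at distance less than $r$ contribute at most $CN^2r^2|\log r|$. For the remaining pairs we use the weak convergence and the continuity of $V$ away from $0$.

\emph{Step 2: making room}. Let $\mathcal C_A$ be the event that the free block is empty and that every bound block $D$ satisfies $\dist(D,A)>\ell_{k(D)+1}/10$. Any admissible family is turned into one in $\mathcal C_A$ by deleting its free block and the bound blocks that violate this condition. A violating block of level $k$ has $\dist(x_D,A)\le\ell_{k+1}$. By \eqref{del:a} and \eqref{sums},
\[ 1\le\Prob(\mathcal C_A)\cdot2\exp\Big(Czn\sum_k\ell_{k+1}^2\ell_k^{-\alpha_1}\Big)\le2e^{Czn}\,\Prob(\mathcal C_A). \]
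Since $n\le CN$, Proposition \ref{p:bound} shows that $\mathcal C_A':=\mathcal C_A\cap\{\|\kb\|_\cX\le\eta\}$ has probability at least $\frac14e^{-Czn}$.

\emph{Step 3: inserting the free block}. Take an outcome in $\mathcal C_A'$ with spins $s$. Adding $A$ as the free block gives an admissible outcome with spins $s+\sigma$, for which $\kappa_\delta\in U$. The event $\mathcal C_A'$ and the weights $W_D$ are invariant under $s\mapsto-s$, and
\[ \tfrac12\big(e^{-H(s+\sigma)}+e^{-H(-s+\sigma)}\big)\ge e^{-H(s)}e^{-H(\sigma)} . \]
By \eqref{joint}, the outcomes obtained in this way have probability at least
\[ \Prob(\mathcal C_A')\int e^{-H(\sigma)}W_A(\sigma)\prod_l\lambda_{a_l}(dq_{a_l}), \]
where the integral runs over the templates of Step 1. Different sets $A$ give disjoint events. Summing over $A$ and using \eqref{rec}, we obtain
\[ T\log\Prob(\kappa_\delta\in U)\ge-N^2E(\kappa)-\sum_l\big(N|b_l|^2-2TN+T|b_l|_\cB|\log z|\big)-o(N^2). \]
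The sum equals $N^2\sum_ie_T(\eta_i)\int f_i+o(N^2)$. Hence the right-hand side is $-N^2I_T(\kappa)-o(N^2)$.
\end{proof}

\section{The yield polygon for specific lattices}\label{s:ex}

In this section $\gamma=0$. Every planar lattice is generated by three vectors with
\[ \eta_1+\eta_2+\eta_3=0,\qquad\eta_i\cdot\eta_j\le0\ \ (i\ne j),\qquad\mathsf b=|\eta_1|\le|\eta_2|\le|\eta_3| . \]
Any non-zero $\xi\in\Lambda$ other than $\pm\eta_i$ is a sum $\xi'+\xi''$ of non-zero lattice vectors with $\xi'\cdot\xi''\ge0$. Then $e_T(\xi)\ge e_T(\xi')+e_T(\xi'')$. By induction on $|\xi|$,
\[ P_T=\{g:\ |g\cdot\eta_i|\le|\eta_i|^2-2T\text{ for }i=1,2,3\}. \]
The third constraint is redundant exactly when $e_T(\eta_3)\ge e_T(\eta_1)+e_T(\eta_2)$, that is, when $T\ge|\eta_1\cdot\eta_2|$. This is a thermal version of Frank's rule: above this temperature, the entropy gained by splitting $\eta_3$ outweighs the cost in self-energy.

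\paragraph{The triangular lattice}
For $\mathsf b=1$ we have $|\eta_1\cdot\eta_2|=\frac12=T_c$. Thus $P_T=(1-2T)P_0$ is a regular hexagon which shrinks to a point at $T_c$.

\paragraph{The square lattice}
For $\Lambda=\Z^2$ we have $P_T=[-(1-2T),1-2T]^2$. A uniform shear stress $N\tau$ on $\Omega=(0,d)^2$ corresponds to $\chi=\tau x_1x_2$, and thus to $f=\tau(x_1,-x_2)$ on $\Omega$. By Corollary \ref{c}, $\cF_T=0$ if and only if $|\tau|d\le2(1-2T)$. This is \eqref{yield}.

\paragraph{Oblique lattices}
If $0<|\eta_1\cdot\eta_2|<T_c$, then $P_T$ changes from a hexagon into a parallelogram at $T=|\eta_1\cdot\eta_2|$. Temperature thus affects the shape of the yield polygon as well as its size.

\appendix

\section{Proof of Proposition \ref{p:en}}\label{app}

We insert in \eqref{E:dual} a sum of test functions whose Hessians have disjoint supports. In this appendix the constants $C$ do not depend on $M$.

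\begin{lem}[One cluster]\label{l:one}
Let $M$ be large, $j\ge0$ and $m,x_0\in\R^2$. There is a smooth function $\chi$, supported in $\overline{B(x_0,\ell_{j+1}/100)}$, such that $\nabla^\perp\chi=2m\log M_j$ on $B(x_0,10\ell_j)$ and
\[ \|\chi\|^2\le\big(1+\tfrac\e2\big)|m|^2\log M_j,\qquad|\nabla^2\chi(x)|\le\frac{C|m|}{|x-x_0|} . \]
\end{lem}

\begin{proof}
Let $x_0=0$. Take a smooth $h$ with $h=1$ on $(-\infty,0]$, $h=0$ on $[1,\infty)$ and $\int h'^2\le1+\frac\e4$. Set $L:=\log(M_j/1000)$, define $w$ by $w^\perp=2m\log M_j$, and let
\[ \chi(x):=(w\cdot x)\,h\Big(\frac1L\log\frac{|x|}{10\ell_j}\Big). \]
Then $\Delta\chi=\frac{w\cdot x}{|x|^2}(2h'/L+h''/L^2)$. Since $\int|\nabla^2\chi|^2=\int(\Delta\chi)^2$,
\[ \|\chi\|^2=\frac{|w|^2}{16}\Big(\frac4L\int h'^2+\frac1{L^3}\int h''^2\Big). \]
This gives the first bound for large $M$. The second follows from $|\nabla^2\chi|\le C|w|/(L|x|)$.
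\end{proof}

Next we modify a test function so that it becomes affine near the bound blocks. Fix $\omega$ and $k\le K$. Let $F\subset\R^2$ be a closed set, possibly empty, with $\dist(F,D)\ge\ell_{i+1}/11$ for every bound block $D$ of level $i<k$. For $\chi$ smooth outside $F$ we set
\[ [\chi]_i^2:=\int_{\R^2\setminus F}\sup\Big\{|\nabla^2\chi(x')|^2:\ |x'-x|\le\min\big\{\ell_i,\tfrac12\dist(x,F)\big\}\Big\}\,dx . \]

\begin{lem}[Flattening]\label{l:flat}
Let $M$ be large, and let $\chi\in H^2_{\rm loc}$ be smooth outside $F$. There is $\tilde\chi$ such that:
\begin{enumerate}[label=(\roman*)]
\item $\tilde\chi$ is affine on $B(x_D,2\ell_i)$ for every bound block $D$ of level $i<k$;
\item $\tilde\chi=\chi$ near $F$. If $\chi$ is affine on an open set $O$, then $\tilde\chi=\chi$ at all points whose distance to $\R^2\setminus O$ is at least $\ell_k$;
\item $\|\tilde\chi-\chi\|\le CM^{-1}[\chi]_k$.
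\end{enumerate}
\end{lem}

\begin{proof}
Take $\zeta\in C_c^\infty(B(0,4))$ equal to $1$ on $B(0,3)$. Let $\chi_k:=\chi$. For $i=k-1,\dots,0$ let
\[ \chi_i:=\chi_{i+1}-\sum_{k(D)=i}\zeta\Big(\frac{\cdot-x_D}{\ell_i}\Big)\big(\chi_{i+1}-\Pi_D\chi_{i+1}\big), \]
where $\Pi_D$ is the first-order Taylor polynomial at $x_D$. We set $\tilde\chi:=\chi_0$.

By \eqref{sep}, the balls $B(x_D,\ell_{i+1}/100)$ of level $i$ are disjoint. Hence $\chi_i$ is affine on $B(x_D,3\ell_i)$. Step $i$ has no effect on a ball $B(x_D,4\ell_i)$ on which $\chi_{i+1}$ is affine. It therefore shrinks any region of affinity by at most $8\ell_i$. Since $\sum_{i'<i}8\ell_{i'}\le\ell_i$, we obtain (i) and (ii).

For (iii), let $\mathsf s_D:=\sup_{B(x_D,4\ell_i)}|\nabla^2\chi_{i+1}|$. By Taylor's formula, $[\chi_i-\chi_{i+1}]_i^2\le C\ell_i^2\sum_D\mathsf s_D^2$. For $x\in B(x_D,\ell_{i+1}/100)$ we have $\frac12\dist(x,F)\ge\ell_{i+1}/25$, so the integrand of $[\chi_{i+1}]_{i+1}^2$ at $x$ is at least $\mathsf s_D^2$. Hence
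\[ \|\chi_i-\chi_{i+1}\|\le[\chi_i-\chi_{i+1}]_i\le\frac C{M_i}[\chi_{i+1}]_{i+1} . \]
Since $[\,\cdot\,]_i\le[\,\cdot\,]_{i+1}$, also $[\chi_i]_i\le(1+C/M_i)[\chi_{i+1}]_{i+1}$. Now (iii) follows from $\sum_i1/M_i\le2/M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:en}]
Let $\rho_s:=\varphi*\sum_as_aq_a$. For $D\in\omega$ and $(j,G)\prec D$ pick $x_G\in G$. Let $\chi_{j,G}$ be the function of Lemma \ref{l:one} with centre $x_G$ and $m=m_G(s)$. We apply Lemma \ref{l:flat} to it with $F=\emptyset$ and $k=j$. Since $[\chi_{j,G}]_j^2\le C|m_G|^2\log M_j$, for large $M$ the result satisfies
\[ \|\tilde\chi_{j,G}\|^2\le(1+\e)|m_G|^2\log M_j . \]
Moreover, $\tilde\chi_{j,G}$ agrees with $\chi_{j,G}$ on $B(x_G,9\ell_j)$ and is supported in $B(x_G,\ell_{j+1}/50)$.

The blocks of level less than $j$ are neutral, and $\nabla^\perp\tilde\chi_{j,G}$ is constant on the cores of each of them. All other cells outside $G$ are at distance more than $\ell_{j+1}/10$ from $G$. Hence $\langle\rho_s,\nabla^\perp\tilde\chi_{j,G}\rangle=2|m_G|^2\log M_j$, and
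\begin{equation}\label{gain}
 \langle\rho_s,\nabla^\perp\tilde\chi_{j,G}\rangle-\|\tilde\chi_{j,G}\|^2\ge(1-\e)|m_G|^2\log M_j .
\end{equation}

We check that the Hessians have disjoint supports. Let $(j',G')\prec D'$ be another cluster with $j'\le j$, and let $B':=B(x_{G'},\ell_{j'+1}/50)$. There are three cases.
\begin{itemize}
\item[-] If $k(D')<j$, then $B'\subset B(x_{D'},2\ell_{k(D')})$.
\item[-] If $x_{G'}\in G$, then $j'<j$ and $B'\subset B(x_G,2\ell_j)$.
\item[-] Otherwise $|x_{G'}-x_G|>\ell_{j+1}/10$, and $B'$ does not meet $B(x_G,\ell_{j+1}/50)$.
\end{itemize}
In each case $\tilde\chi_{j,G}$ is affine on $B'$. Inserting the sum of all $\tilde\chi_{j,G}$ in \eqref{E:dual} and using \eqref{gain} proves \eqref{en:a}.

For \eqref{en:b} we may assume that $A\ne\emptyset$. Let $\rho$ be the part of $\rho_s$ that belongs to $A$; it is neutral. Let $F:=\bigcup_{a\in A}\overline{B(a,3)}$, which satisfies the distance condition with $k=K$ by \eqref{sep}. Write $d(x):=\dist(x,F)$. The Hessian of the Airy function $\chi_\rho$ is biharmonic outside $F$, so the interior estimate gives
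\[ \sup_{B(x,d(x)/2)}|\nabla^2\chi_\rho|^2\le\frac C{d(x)^2}\int_{B(x,3d(x)/4)}|\nabla^2\chi_\rho|^2 . \]
On the last ball $d$ is comparable to $d(x)$. By Fubini's theorem, $[\chi_\rho]_K\le C\|\chi_\rho\|$.

Let $\tilde\chi_\rho$ be given by Lemma \ref{l:flat} with $k=K$. It equals $\chi_\rho$ near $F$ and is affine near every bound block. Thus $\langle\rho_s,\nabla^\perp\tilde\chi_\rho\rangle=2E(\rho)$. For large $M$ we also have $\|\tilde\chi_\rho\|^2\le(1+\e)E(\rho)$. If $(j,G)\prec D$ with $D$ bound, then $\tilde\chi_{j,G}$ is supported in $B(x_D,2\ell_{k(D)})$, where $\tilde\chi_\rho$ is affine. Inserting the sum of $\tilde\chi_\rho$ and these functions in \eqref{E:dual} proves \eqref{en:b}.
\end{proof}

\end{document}
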